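\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem*{conjA}{Conjecture A}
\newtheorem*{conjB}{Conjecture B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\len}{length}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\co{\mathcal O}
\def\gp{\mathfrak p}
\def\gq{\mathfrak q}
\def\ga{\mathfrak a}

\begin{document}
\title{Log ramification via curves on singular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
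\begin{abstract}
We decide two conjectures of Barrientos and Esnault--Kerz, which compare the Abbes--Saito log conductor of a sheaf of any rank on a normal variety with its Swan conductors on curves. Conjecture A is true in full generality. Conjecture B is false, already in rank 1 on the affine plane. It is true up to an error bounded by the rank times a constant of the singularities, and it is true exactly when the boundary is toroidal or is a local complete intersection with canonical singularities. At a point of a normal surface, it holds for all sheaves if and only if the boundary has at worst a node there.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The wild ramification of an $\ell$-adic sheaf can be measured in two ways. Following Deligne, one can restrict the sheaf to all curves and use the classical Swan conductor. Following Abbes and Saito \cite{AS}, one can instead attach a conductor to each generic point of the boundary. The second method gives only finitely many numbers, and one would like them to control the first.

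More formally, let $X$ be a normal variety in characteristic $p>0$, let $D$ be an integral Cartier divisor with generic point $\xi$ and smooth complement $U$, and let $\F$ be a lisse sheaf on $U$. The expected formula is
\begin{equation}\label{formula}
\sup_{C,z}\frac{\Sw_z(\F|_C)}{m_z(D|_C)}=\Sw_\xi(\F),
\end{equation}
where $C$ runs over the normalized curves on $X$ meeting $U$, and $z$ over their points above $D$. Barrientos \cite{Bar} proved \eqref{formula} for $X$ smooth and $\F$ of rank 1, with $z$ restricted to the smooth locus of $D$. Building on an expectation of Esnault and Kerz \cite{EK}, he stated two conjectures for normal $X$ and any rank. Hu \cite{Hu} proved both in any rank for smooth $X$, with $D$ a simple normal crossings divisor in Conjecture A and a smooth divisor in Conjecture B. He left the singular case open.

This article treats the singular case, in any rank and without assuming resolution of singularities.
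\begin{itemize}
\item Conjecture A is true (Theorem \ref{thmA}).
\item At every point of $D$, the supremum over curves equals a supremum over divisorial valuations. It lies between $\Sw_\xi(\F)$ and $\Sw_\xi(\F)+c\cdot\rk\F$, where $c$ depends only on $(X,D)$ (Theorem \ref{thmB}).
\item Conjecture B, which is \eqref{formula}, holds under a dimension condition on the jet schemes of $D$. This covers toroidal pairs, and all $D$ which are local complete intersections with canonical singularities (Corollary \ref{canonical}).
\item Conjecture B is false in rank 1 on $\mathbb A^2$ (Example \ref{plane}). It fails locally whenever $D$ is worse than nodal in codimension one, and also for an isolated complete intersection singularity with $D$ normal (Theorem \ref{thmC}). For surfaces we obtain a complete classification (Corollary \ref{surfaces}).
\end{itemize}

The upper bounds come from a maximum principle. We place a given curve in a family over an auxiliary surface and apply the semicontinuity theorem of Deligne and Laumon. The singularities of that surface cause an error. We then twist the family by a perturbed power of Frobenius, which magnifies the conductors and leaves the error fixed. The counterexamples come from logarithmic one-forms which acquire worse poles on a blow-up.

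\section{Conjectures A and B}
Let $k$ be a perfect field of characteristic $p>0$. Throughout, $X$ is a normal variety of dimension $d$ over $k$, and $D$ is an effective Cartier divisor whose complement $U$ is smooth. The sheaf $\F$ is lisse of rank $n$ on $U$, with coefficients in $\overline{\mathbb Q}_\ell$ or in a finite field $\Lambda$ of characteristic $\ell\neq p$.

For a divisorial valuation $v$ of $k(X)$ with value group $\mathbb Z$, let $r_1(v),\dots,r_n(v)$ be the logarithmic Abbes--Saito slopes of $\F$ at $v$, and let $\Sw_v(\F)$ be their sum. We identify the generic point of a prime divisor with its valuation.

\begin{defn}
A \emph{branch} $\gamma$ is the completion, at a point above $D$, of the normalization of an integral curve on $X$ that meets $U$. We write $\Sw(\gamma)$ for the Swan conductor of $\gamma^*\F$, and $m(\gamma)$ for the multiplicity of $\gamma^*D$.
\end{defn}

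\subsection{Statement of Conjecture A}
\begin{conjA}[\cite{EK,Bar}]
Let $\Delta$ be an effective Cartier divisor supported on $D$. The following are equivalent.
\begin{itemize}
\item[(i)] $\Sw(\gamma)\le\ord\gamma^*\Delta$ for every branch $\gamma$.
\item[(ii)] Let $X'\supset U$ be any smooth variety in which $U$ is the complement of a simple normal crossings divisor, and let $f:X'\to X$ extend the inclusion of $U$. Then $\Sw_{\xi'}(\F)\le\ord_{\xi'}f^*\Delta$ at every generic point $\xi'$ of $X'\setminus U$.
\end{itemize}
\end{conjA}

\subsection{Statement of Conjecture B}
\begin{conjB}[\cite{Bar}]
If $D$ is integral with generic point $\xi$, then $\sup_\gamma\Sw(\gamma)/m(\gamma)=\Sw_\xi(\F)$.
\end{conjB}

Slopes are unchanged by extension of $k$ and by reduction of a lattice modulo $\ell$. From now on we therefore assume that $k$ is algebraically closed and that $\F$ is trivialized by a finite Galois covering $V\to U$. Extending $k$ may split $D$ into conjugate components, so we allow $D$ to be reducible. For a closed point $x\in D$, put
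\[
s_x(\F)=\sup_{\gamma\text{ centred at }x}\frac{\Sw(\gamma)}{m(\gamma)},
\qquad
\rho_x(\F)=\max_\xi\Sw_\xi(\F),
\]
where $\xi$ runs over the generic points of the components of $D$ through $x$. For reduced $D$ we will see that $s_x(\F)\ge\rho_x(\F)$. Conjecture B thus says that equality holds at every $x$.

\subsection{Remarks on earlier work}
Conjecture A for $\Delta=0$ is due to Kerz and Schmidt \cite{KS}, after Wiesend. Our proof combines their idea of blowing up along a curve with Hu's theorem. Hu \cite{Hu2} has also treated the largest slope in the smooth case; see \cite{HT} for related bounds. For smooth $X$, the inequality $s_x(\F)\le\rho_x(\F)+n$ follows from the work of Hu and Yang \cite{HY}.

It is known that, in the presence of singularities, tameness in codimension one need not imply tameness on curves; see \cite{KS} and Artin's wild quotient singularities \cite{Art}. These examples already point to a failure of Conjecture B. Our maximum principle was suggested by the semicontinuity and convexity properties of irregularity in characteristic zero \cite{And,Ked2}. The link between canonical singularities and jet schemes is due to Musta\c t\u a \cite{Mus}.

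In dimension at least three our necessary and sufficient conditions do not meet. For instance, when $X$ is smooth and $D$ is normal but not canonical, we prove Conjecture B only for sheaves whose slopes along $D$ are at least $1$.

\section{Background}
\subsection{Conductors for general discrete valuation fields}
Let $K$ be the completion of a function field at a divisorial valuation $\ord$. Choose a uniformizer $x_1$ and lifts $x_2,\dots,x_d$ of a separating transcendence basis of the residue field. The Taylor homomorphism
\[
\theta:K\to K[[h_1,\dots,h_d]],\qquad x_1\mapsto x_1(1+h_1),\quad x_i\mapsto x_i+h_i\ \ (i\ge2),
\]
extends uniquely to any finite separable extension $L$, as $\theta(y)=\sum_\alpha y_\alpha h^\alpha$ with $y_0=y$. The \emph{order} of a one-form with coefficients algebraic over $K$ is the least order of its coefficients in the basis $d\log x_1,dx_2,\dots,dx_d$.

\begin{prop}\label{taylor}
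Let $r\ge0$. The largest logarithmic slope of $L/K$ is at most $r$ if and only if $\theta(y)$ converges on the polydisc $\{\ord h_i>r\}$ for all $y\in L$. In that case $\ord y_\alpha\ge\ord y-r|\alpha|$.
\end{prop}
\begin{proof}
The equivalence restates the geometric description of the logarithmic filtration in \cite[\S\S1.1--1.3]{Sai}. For rational $r'>0$, the group $G^{r'}_{K,\log}$ fixes $L$ exactly when the pull-back of $L$ to the closed polydisc $\{\ord h_i\ge r'\}$ splits geometrically. For the estimate, note that $\theta(a)/a\in1+(h)\co_K[[h]]$ for $a\in K^\times$. So $\theta$ preserves the Newton polygon of the minimal polynomial of $y$, for the Gauss valuation of each such polydisc with $r'>r$. Hence $\theta(y)$ has Gauss valuation $\ord y$.
\end{proof}

\subsection{Two theorems on restriction to curves}
\begin{thm}[Hu \cite{Hu}]\label{hu}
Conjecture B holds if $X$ and $D$ are smooth.
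\end{thm}

\begin{thm}[Deligne--Laumon {\cite[2.1.1]{Lau}}]\label{DL}
Let $Y\to S$ be a smooth separated relative curve over an excellent noetherian $k$-scheme. Let $H\subset Y$ be closed, and finite and flat over $S$. Let $\G$ be lisse of constant rank on $Y\setminus H$. Then $s\mapsto\sum_{y\in H_{\bar s}}(\Sw_y(\G|_{Y_{\bar s}})+\rk\G)$ is lower semicontinuous on $S$.
\end{thm}

\subsection{Perturbations of Frobenius}
We write $b_+=\max(b,0)$. The letter $q$ always denotes a power of $p$.

\begin{lem}\label{herbrand}
Let $s,\lambda,z\in\sigma k[[\sigma]]$ be nonzero, with $z'=dz/d\sigma\neq0$. Embed $K=k((T))$ in $L=k((\sigma))$ by the $q$-th power map on $k$ and by $T\mapsto\varphi=s^q(1+\lambda^qz)$. If a representation $M$ of $G_K$ has slopes $r_i$, then as $q\to\infty$,
\[
\Sw_L(M)\ge q\sum_i(r_i\ord s-\ord\lambda)_+-O(1).
\]
\end{lem}
\begin{proof}
The extension is separable of degree $e=q\ord s$. Its logarithmic different is $\delta=\ord(\sigma\varphi'/\varphi)=q\ord\lambda+\ord(\sigma z')$. In $k[[\sigma,h]]$ we have
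\[
\varphi(\sigma(1+h))/\varphi(\sigma)-1\equiv(\sigma\varphi'/\varphi)\,h\pmod{(h^q,\lambda^qh^2)}.
\]
So a conjugate $\sigma(1+h)\ne\sigma$ of $\sigma$ satisfies $\ord h\le\max(\delta/(q-1),\ord\sigma z')$. This is bounded by a constant $C$ independent of $q$. By Herbrand's theory, in the form for non-Galois extensions \cite[Appendice]{Del}, we get $G_K^r=G_L^{er-\delta}$ whenever $er-\delta>C$. For large $q$, each slope $r_i$ with $r_i\ord s>\ord\lambda$ therefore gives a slope $er_i-\delta$ over $L$.
\end{proof}

\section{Conductors on varieties}
Our questions are local. In this section and the next we may thus assume that $X=\Spec A$ and $D=\operatorname{div}(t)$.

\begin{defn}
An \emph{arc} is a morphism of schemes $\gamma:\Spec\Omega[[s]]\to X$, with $\Omega$ an algebraically closed field, which sends the generic point into $U$ and the closed point into $D$. We define $m(\gamma)$, $\Sw(\gamma)$ and the slopes $r_i(\gamma)$ as for branches. For $a\ge0$ and a generic point $\xi$ of a reduced $D$, put
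\[
S_a(\gamma)=\sum_i\Big(\frac{r_i(\gamma)}{m(\gamma)}-a\Big)_+,\qquad S_a(\xi)=\sum_i(r_i(\xi)-a)_+.
\]
\end{defn}
Since $k$ is perfect, an arc maps $k$ into $\Omega$. So it is an $\Omega$-arc of $X_\Omega$ centred at a closed point. Replacing $\gamma(s)$ by $\gamma(s^e)$, with $p\nmid e$, does not change $S_a(\gamma)$.

\begin{lem}\label{arcs}
Every $k$-arc $\gamma$ centred at $x$ satisfies $\Sw(\gamma)\le m(\gamma)s_x(\F)$.
\end{lem}
\begin{proof}
By Artin approximation, $\gamma$ is a limit of arcs given by algebraic power series. By Krasner's lemma, sufficiently close arcs have the same $m$ and the same pull-back of $V$. An algebraic arc factors through a branch, by an extension of some degree $e$. This multiplies $m$ by $e$ and the Swan conductor by at most $e$.
\end{proof}
Applying this over $\Omega$, we see that the upper bound in Theorem \ref{hu} holds for all arcs centred in the smooth locus of $D$.

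\subsection{Curves and divisorial valuations}
\begin{lem}\label{curvetoval}
Let $\gamma$ be a branch centred at $x$. There is a divisorial valuation $v$ centred at $x$ such that $\Sw(\gamma)\le\Sw_v(\F)$, and $v(\Delta)=\ord\gamma^*\Delta$ for every effective Cartier divisor $\Delta$ supported on $D$.
\end{lem}
\begin{proof}
Let $\eta\in U$ be the generic point of the curve. Choose generators $y_2,\dots,y_d$ of the maximal ideal of $\co_{U,\eta}$, and choose $s\in\co_{U,\eta}$ lifting a uniformizer of $\gamma$. Then $(s,y)$ is \'etale at $\eta$, so $\gamma^*$ lifts to an embedding $\co_{U,\eta}\to k((s))[[y]]$ of $k[s,y]$-algebras. By the inverse function theorem, its image consists of series convergent near $y=0$.

Substitute $y_i=s^Mw_i$ with $M$ large. Then generators of $A$ map into $k[[s,w]]$, they are congruent modulo $s$ to their values at $x$, and $t$ maps to $s^{m(\gamma)}$ times a unit. These series are algebraic over $k(s,w)$. They therefore define a morphism $Y\to X$ from an \'etale neighbourhood $Y$ of the origin of $\Spec k[s,w]$. After shrinking $Y$, the preimage of $D$ is supported on the smooth irreducible divisor $\{s=0\}$.

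Let $v$ be the restriction of $\ord_s$ to $k(X)$. Since $k(s,w)\subset k(X)\subset k(Y)$, it is divisorial, and $k(Y)/k(X)$ is unramified along $\{s=0\}$. The branch $\gamma$ is $\{w=0\}$, which is transversal to $\{s=0\}$. This gives the assertion on $\Delta$, and Theorem \ref{hu} on $Y$ gives the inequality.
\end{proof}

\begin{lem}\label{valtocurve}
Let $v$ be a divisorial valuation with centre in $D$, and let $x$ be a closed point in the closure of the centre. Then $s_x(\F)\ge\Sw_v(\F)/v(D)$.
\end{lem}
\begin{proof}
We may assume $d\ge2$. Choose a normal variety $X'$, proper and birational over $X$, on which $v$ is a prime divisor $E$. Choose $x'\in E$ above $x$, and fix $\varepsilon>0$. Apply Theorem \ref{hu} to an open set where $X'$ and $E$ are smooth and $E$ supports the pull-back of $D$. It gives a branch $\gamma_0$, centred at a point $x_0\in E$ of that open set, with
\[
\Sw(\gamma_0)/m(\gamma_0)>\Sw_v(\F)/v(D)-\varepsilon.
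\]
Let $B$ be the normalization of an integral curve in $E$ through $x_0$ and $x'$. Take \'etale coordinates centred at $x_0$, the first of which defines $E$, and translate $\gamma_0$ by the points of $B$. This gives an algebraic family of arcs with constant $m$, parametrized by an \'etale neighbourhood in $B$ of a point above $x_0$. By Theorem \ref{DL}, its geometric generic member $\beta$ has $\Sw(\beta)\ge\Sw(\gamma_0)$.

Over a large finite extension $\kappa$ of $k(B)$, the arc $\beta$ is given by algebraic series in $\kappa[[\sigma]]$. A component of $\beta^*V$ is then a totally ramified Galois extension $\kappa((\varpi))$, with group $I$. Take $\varpi$ algebraic over $\kappa(\sigma)$. The lift of $\beta$ to $V$, the element $\sigma=b\varpi^{|I|}+\cdots$, and the conjugates $g\varpi$ are algebraic series in $\varpi$. Embed $\kappa$ in $k((u))$ by a place above $x'$. All these series converge near $0$.

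Let $M$ be large, with $M'=M-\ord b$ prime to $p|I|$. Substituting $\sigma=u^M$ in $\beta$ gives a $k$-arc $\gamma_M$ centred at $x$, with $m(\gamma_M)=Mm(\beta)+O(1)$. The equation $\sigma(\varpi)=u^M$ has $|I|$ roots of order $M'/|I|$. If $\varpi_M$ is one of them, they are the $(g\varpi)(\varpi_M)$. So $L=k((u))(\varpi_M)$ is Galois with group $I$, and is a component of $\gamma_M^*V$.

Let $g\ne1$ lie in the wild inertia group, with lower ramification number $i(g)$ on $\kappa((\varpi))$. Since $\ord_L\varpi_M=M'$ is prime to $p$, its lower ramification number on $L$ is
\[
\ord_L(g\varpi_M/\varpi_M-1)=M\,i(g)+O(1).
\]
The formula $\Sw=|I|^{-1}\sum_{j\ge1}|I_j|\operatorname{codim}\F^{I_j}$ gives $\Sw(\gamma_M)=M\Sw(\beta)+O(1)$. Now let $M\to\infty$ and use Lemma \ref{arcs}.
\end{proof}

\subsection{Arcs close to Frobenius}
\begin{lem}\label{generic}
Suppose $D$ is reduced. There is a dense open subset $D^\circ$ of the smooth locus of $D$ with the following property. Let $\beta$ be an arc centred in $D^\circ$, on the component with generic point $\xi$. Suppose that for some $l>0$,
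\[
\beta^*A\subset\Omega[[\sigma^q]]+\sigma^l\Omega[[\sigma]],\qquad
\beta^*t\in\Omega[[\sigma^q]]\cdot(1+\sigma^l\Omega[[\sigma]]).
\]
Then $\Sw(\beta)\le\sum_i\max\big(r_i(\xi)m(\beta)/q,\ r_i(\xi)m(\beta)-l\big)$.
\end{lem}
\begin{proof}
The slope decomposition at $\xi$ spreads out to a decomposition $\F=\bigoplus_r\F_r$ over the complement of $D$ in an affine \'etale neighbourhood $X'$ of $\xi$. We may assume that $X'$ has \'etale coordinates $x_1=t,x_2,\dots,x_d$, and that $\{t=0\}$ is irreducible in $X'$. Let $D^\circ$ be the union over $\xi$ of the images of these divisors. Then $\beta$ lifts to $X'$.

Let $V_r$ be the Galois covering cut out by the monodromy of $\F_r$, and let $y\in\co(V_r)$ be integral over $X'$. By Proposition \ref{taylor} and normality, $t^{r|\alpha|}y_\alpha$ is integral over $X'$. So $y_\alpha$ has order at least $-r|\alpha|m(\beta)$ on any lift of $\beta$ to $V_r$.

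Put $\mathfrak c=(h^q,\sigma^lh)$. By hypothesis $\beta(\sigma(1+h))$ and $\beta(\sigma)$ agree modulo $\mathfrak c$, and the ratio of their values on $t$ lies in $1+\mathfrak c$. By \'etaleness the same holds on $X'$. Hence the one-variable Taylor series of $\beta^*y$ is obtained from $\theta(y)$ by substituting elements of $\mathfrak c$ for $h_1,\dots,h_d$. It converges when $\min(q\ord h,\,l+\ord h)>r\,m(\beta)$. By Proposition \ref{taylor} in dimension one, the slopes of $\beta^*\F_r$ are at most $\max(r\,m(\beta)/q,\,r\,m(\beta)-l)$.
\end{proof}

\subsection{Example of a curve through a singular point}
Write $\mathcal L(f)$ for the Artin--Schreier sheaf of a function $f$.

\begin{exa}\label{plane}
Let $X=\Spec k[x,y]$ and $t=y^p-x^{pb+1}$, with $b\ge1$. The divisor $D$ is integral. Take $\F=\mathcal L(x/t^p)$. At the generic point $\xi$ of $D$,
\[
\frac{x}{t^p}=\Big(\frac{y}{x^bt}\Big)^p-\frac1{x^{pb}t^{p-1}}
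\quad\text{is equivalent to}\quad
\frac{y}{x^bt}-\frac1{x^{pb}t^{p-1}} .
\]
The last function has a pole of order exactly $p-1$, also for $p=2$. So $\Sw_\xi(\F)=p-1$. The line $y=0$ has $m=pb+1$, and on it $x/t^p=\pm x^{1-pm}$. Therefore
\[
\frac{\Sw(\gamma)}{m(\gamma)}=p-\frac1{pb+1}>p-1.
\]
Thus Conjecture B fails in rank 1 in every characteristic $p>0$, and the restriction to smooth points of $D$ in the main theorem of \cite{Bar} is necessary.
\end{exa}

\section{Theorem B}
For a closed subset $Z\subset D$, let $J_N(D)_Z$ be the scheme of $N$-jets $\Spec k[h]/h^{N+1}\to D$ centred in $Z$. We say that $Z$ satisfies $(J_N)$ if
\begin{equation}\tag{$J_N$}
\dim J_N(D)_Z<(N+1)(d-1).
\end{equation}
The pair $(X,D)$ is \emph{toroidal} at a point if, \'etale locally there, it is a toric variety with its reduced boundary.

\begin{thm}[Theorem B]\label{thmB}
Let $x\in D$ be a closed point.
\begin{itemize}
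\item[(1)] $s_x(\F)=\sup_v\Sw_v(\F)/v(D)$, where $v$ runs over the divisorial valuations whose centre lies in $D$ and specializes to $x$.
\end{itemize}
Suppose $D$ is reduced. There is a constant $c$, depending only on $(X,D)$ and equal to $1$ if $X$ is smooth, such that the following hold for all $\F$ and $x$.
\begin{itemize}
\item[(2)] $\rho_x(\F)\le s_x(\F)\le\rho_x(\F)+cn$.
\item[(3)] Suppose $\Sing D$ satisfies $(J_N)$ for some $N\ge1$. Then for every branch $\gamma$ centred at $x$ and every $a\ge c/N$,
\[
S_a(\gamma)\le\max_\xi S_a(\xi),
\]
the maximum being over the components through $x$. In particular, $s_x(\F)=\rho_x(\F)$ if all the slopes $r_i(\xi)$ are at least $c/N$.
\item[(4)] Suppose $(X,D)$ is toroidal outside a closed subset $Z\subset D$ which satisfies $(J_N)$ for all $N\ge1$. Then $s_x(\F)=\rho_x(\F)$.
\end{itemize}
\end{thm}

Direct sums of the sheaves in Example \ref{plane}, with $b\to\infty$, show that no constant smaller than $1$ works in (2) for all smooth $X$.

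\begin{coro}\label{canonical}
Conjecture B holds for all $\F$ if $(X,D)$ is toroidal, or if $D$ is a normal local complete intersection with canonical singularities. If $X$ is smooth and $D$ is normal, it holds for all $\F$ whose slopes along $D$ are at least $1$.
\end{coro}
\begin{proof}
In the toroidal case take $Z=\emptyset$ in (4). For a normal local complete intersection $D$, the number $(N+1)\dim D-\dim J_N(D)_Z$ is at least the minimal log discrepancy of $D$ along $Z$. In positive characteristic this is the jet formula together with inversion of adjunction, see \cite[\S3]{IR}. If $D$ is canonical and $Z=\Sing D$, that log discrepancy is at least $1$, so (4) applies. If $X$ is smooth and $D$ is normal, then $\dim J_1(D)_{\Sing D}\le(d-3)+d$, so (3) applies with $N=1$.
\end{proof}

We prove the maximum principle in \S\ref{local}, and construct the families to which it applies in \S\ref{global}.

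\subsection{Local setting}\label{local}
A \emph{test surface} is a complete noetherian local $k$-domain $R$ of dimension $2$, together with a surjection $R\to k[[s]]$. We denote the kernel by $\gp$.

\begin{defn}\label{deformation}
Let $\gamma$ be a $k$-arc and let $a>0$ be rational. A \emph{deformation of $\gamma$ of level $a$} consists of a test surface $R$, an element $\lambda\in R$, and a $k$-homomorphism $\Gamma=\sum_j\Gamma_jh^j:A\to R[[h]]$. With $\tau=\Gamma_0(t)$, we require:
\begin{itemize}
\item[(a)] $\lambda^e=\tau^{ae}$ for some integer $e\ge1$ with $ae\in\mathbb Z$;
\item[(b)] $\Gamma$ reduces modulo $\gp$ to $\gamma(s(1+\lambda h))$;
\item[(c)] $\Gamma(t)\in\tau(1+hR[[h]])$, and $\Gamma_j(A)\subset\sqrt{\tau R}$ for $j\ge1$.
\end{itemize}
It is \emph{narrow} if $\Gamma\equiv\Gamma_0$ modulo $\lambda h$ and $\Gamma(t)\in\tau(1+\lambda hR[[h]])$. Its \emph{centres} are the images in $D$, under $\Gamma_0$, of the generic points of $\{\tau=0\}$.
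\end{defn}

\begin{prop}[Maximum principle]\label{max}
Suppose $D$ is reduced and $\gamma$ has a deformation of level $a$.
\begin{itemize}
\item[(i)] If $\Sw(\beta)\le\rho\,m(\beta)$ for every arc $\beta$ centred at one of the centres, then $S_a(\gamma)\le\rho$.
\item[(ii)] If the deformation is narrow and its centres lie in $D^\circ$, then $S_a(\gamma)\le\max_\xi S_a(\xi)$, the maximum being over the components containing a centre.
\end{itemize}
\end{prop}

We need two lemmas on complete surfaces. For a height one prime $\gq$ not containing $\tau$, put $m_\gq=\len R/(\gq,\tau)$. This is the order of $\tau$ on the normalization $k[[\sigma]]$ of $R/\gq$.

\begin{lem}\label{pencil}
Let $R$ be a test surface, let $\tau\notin\gp$ be a non-unit, and let $\varepsilon>0$. There are a normal domain $R'$, finite over $R$ and containing it, and a system of parameters $(u,\tau)$ of $R'$ such that $R'/u$ is reduced and
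\[
\sum_{\gq\text{ above }\gp}m_\gq\ge(1-\varepsilon)\sum_\gq m_\gq .
\]
In both sums $\gq$ runs over minimal primes of $u$.
\end{lem}
\begin{proof}
We use the following consequence of Epp's theorem \cite{Epp}. For a nonzero non-unit $g\in R$, there is a finite extension $k((g_0))$ of $k((g))$ such that $R'/g_0$ is reduced, where $R'$ is the normalization of $R$ in a compositum. Indeed, we may assume $R$ normal. The residue field at a minimal prime $\gq$ of $g$ is $k((\sigma))$, whose largest perfect subfield is $k$. So Epp's theorem makes the ramification indices of $k[[g]]\to R_\gq$ equal to $1$ after a finite base change. As $k$ is perfect, this persists under further base change, and one extension works for all $\gq$. Then $R'/g_0$ is generically reduced and Cohen--Macaulay, hence reduced.

Apply this to $\tau$, and replace $\gp$ by a prime above it. Replacing $\tau$ by $\tau_0$ rescales all the $m_\gq$ equally. So we may assume that $R$ is normal and that $O=R/\tau$ is reduced. Let $\tilde O$ be the normalization of $O$, and put $\delta=\len(\tilde O/O)$. The image $I\subset O$ of the symbolic power $\gp^{(b)}$ has colength $bm_\gp$. Since $k$ is infinite, some $f\in\gp^{(b)}$ generates $I\tilde O$. Then
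\[
\len R/(f,\tau)=\len\tilde O/f\tilde O\le\len\tilde O/I=bm_\gp+\delta .
\]
Thus $\gp$ accounts for a proportion at least $bm_\gp/(bm_\gp+\delta)$ of the intersection number of $\operatorname{div}f$ and $\operatorname{div}\tau$. By the projection formula, this proportion is preserved in finite extensions. Take $b$ large, apply the first paragraph to $g=f$, and put $u=g_0$.
\end{proof}

\begin{lem}\label{semicont}
Let $R',u,\tau$ be as in Lemma \ref{pencil}, and let $\Omega$ be an algebraic closure of $k((u))$. There is a non-unit $z\in R'$ with $dz\ne0$ on every branch $\gq$ of $\{u=0\}$. There are also a constant $C$ and finitely many morphisms $\beta_j:\Spec\Omega[[\sigma]]\to\Spec R'$, centred at generic points of $\{\tau=0\}$, with the following properties. The orders $m_j=\ord\beta_j^*\tau$ satisfy $\sum_jm_j=\sum_\gq m_\gq$, and for every lisse $\Lambda$-sheaf $\G$ on $\Spec R'[1/\tau]$,
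\[
\sum_\gq\Sw(\G|_\gq)\le\sum_j\Sw(\beta_j^*\G)+C\rk\G .
\]
\end{lem}
\begin{proof}
For each $\gq$, the condition $dz=0$ defines a proper $k$-subspace of the maximal ideal. So $z$ exists. The map $\pi:\Spec R'\to\Spec k[[u,z]]$ is finite and flat, and it is \'etale above the generic point of $\{u=0\}$. Let $g\in k[[u]][z]$ be the Weierstrass polynomial of the product of its discriminant and the norm of $\tau$. Then $\pi_*\G$ is lisse on $k[[u,z]][1/g]$.

The ring $k[[u,z]]$ is the $g$-adic completion of the henselization of $k[[u]][z]$ at $(u,z)$. By Elkik \cite[Th\'eor\`eme 5]{Elk}, the two rings have the same finite \'etale coverings after inverting $g$. So $\pi_*\G$ descends to the complement of $\{g=0\}$ in an \'etale neighbourhood of the origin of $\mathbb A^1_{k[[u]]}$. Theorem \ref{DL} gives
\[
\Sw(\pi_*\G|_{u=0})\le\sum_{\zeta\in\Omega,\ g(\zeta)=0}\big(\Sw_\zeta(\pi_*\G)+\rk\pi_*\G\big).
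\]
For each $\zeta$, the normalization of $R'\otimes_{k[[u,z]]}\Omega[[z-\zeta]]$ is a product of rings $\Omega[[\sigma]]$. Let the $\beta_j$ be the factors on which $\tau$ is not a unit; on the others $\G$ is unramified. Since $u$ is a unit on them, they are centred at generic points of $\{\tau=0\}$. Both $\sum m_j$ and $\sum m_\gq$ equal the Weierstrass degree of the norm of $\tau$. The inequality now follows from the induction formula $\Sw(\operatorname{Ind}M)=\Sw(M)+\rk M\cdot\Sw(\operatorname{Ind}\Lambda)$, applied on both sides.
\end{proof}

\begin{proof}[Proof of Proposition \ref{max}]
Fix $\varepsilon>0$, and take $R',u,z,\beta_j,C$ from the two lemmas. For each $q$, define a ring homomorphism
\[
f_q^*:A\to R',\qquad y\mapsto\sum_j\Gamma_j(y)^qz^j .
\]
By (c), $f_q^*t$ is $\tau^q$ times a unit. So $\G_q=f_q^*\F$ is lisse of rank $n$ on $\Spec R'[1/\tau]$. We estimate both sides of Lemma \ref{semicont} for $\G_q$ as $q\to\infty$.

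Let $\gq$ lie above $\gp$. By (b), the restriction of $f_q^*$ to $\gq$ is $\gamma^*$ followed by the embedding of Lemma \ref{herbrand}. On this branch $\ord s=m_\gq/m(\gamma)$ and $\ord\lambda=am_\gq$. Hence
\[
\Sw(\G_q|_\gq)\ge q\,m_\gq S_a(\gamma)-O(1).
\]

The arc $f_q\circ\beta_j$ has multiplicity $qm_j$. By (c), it is centred at a centre of the deformation. In case (i), its Swan conductor is at most $qm_j\rho$. In case (ii), it satisfies the hypothesis of Lemma \ref{generic} with $l=qam_j$. Its Swan conductor is then at most $qm_j\rho+O(1)$, where now $\rho=\max_\xi S_a(\xi)$.

The constant $C$ does not depend on $q$. Dividing by $q$ and passing to the limit gives $(1-\varepsilon)S_a(\gamma)\le\rho$. Let $\varepsilon\to0$.
\end{proof}

\subsection{Global setting}\label{global}
We keep $D$ reduced, and fix a $k$-arc $\gamma$ centred at $x$.

\begin{lem}\label{test}
Let $W$ be an integral variety over $X$, and let $w:\Spec k[[s]]\to W$ lift $\gamma$. Let $Z\subset D$ be a closed subset whose preimage has codimension at least $2$ in $W$. Suppose $\gamma^*t$ is an $e$-th power. Then $w$ extends to a test surface $\Spec R\to W$ such that the image $\tau$ of $t$ is an $e$-th power in $R$, and no generic point of $\{\tau=0\}$ maps into $Z$.
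\end{lem}
\begin{proof}
Lift $w$ to the subscheme $\{\vartheta^e=t\}$ of $W\times\Spec k[s,\vartheta]$, using $s$ as parameter. Let $B$ be the completed local ring at its centre. It is equidimensional, of some dimension $b\ge2$, and it surjects onto $k[[s]]$ with kernel $\gp$. Let $\mathfrak b$ be the ideal of the preimage of $Z$. Then $\dim B/t=b-1$ and $\dim B/\mathfrak b\le b-2$.

No non-maximal prime contains both $t$ and $\gp$. By prime avoidance there are $f_1,\dots,f_{b-2}\in\gp$ with $\dim B/(f,t)=1$ and $\dim B/(f,\mathfrak b)\le0$. Let $R$ be the quotient of $B$ by a minimal prime of $(f)$ contained in $\gp$. It has dimension at least $2$ by Krull's theorem, hence exactly $2$, and it has the required properties.
\end{proof}

The next lemma is a form of the Newton lemma of Tougeron and Elkik \cite{Elk}. Write $A=k[y_1,\dots,y_M]/(g)$, where $y_1=t$ and $g$ is a column of polynomials.

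\begin{lem}\label{newton}
There is an integer $c_0\ge1$ with the following property. Let $S$ be a complete noetherian local $k$-domain, let $0\ne\tau\in S$, and let $\ga$ be a proper ideal. Suppose $y\in S^M$ satisfies $y_1\in\tau S^\times$ and $g(y)\equiv0$ modulo $\tau^{2c_0}\ga$. Then $y$ is congruent modulo $\tau^{c_0}\ga$ to a point of $X(S)$.
\end{lem}
\begin{proof}
Since $U$ is smooth, $k[y][1/t]/(g)^2\to A[1/t]$ has a section. We can write it as $y\mapsto y-t^{-c_0}Pg$, with $P$ a matrix of polynomials. Let $J$ be the Jacobian matrix of $g$. After increasing $c_0$ and rescaling $P$, the entries of $t^{c_0}g-JPg$ lie in $(g)^2$. Put $y^+=y-y_1^{-c_0}P(y)g(y)$. Then $y^+\equiv y$ modulo $\tau^{c_0}\ga$, and $y_1^+\in\tau S^\times$. By Taylor's formula, $g(y^+)\equiv0$ modulo $\tau^{2c_0}\ga^2$. Iterate and pass to the limit.
\end{proof}

Put $c=1$ if $X$ is smooth, and $c=2c_0$ otherwise. For general $X$, take the maximum over a finite affine cover on which $D$ is principal.

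\begin{prop}\label{existence}
Let $Z\subset D$ be closed and nowhere dense. Let $a>0$ be rational, with denominator $e$ prime to $p$. In each of the following cases, $\gamma(s^e)$ has a deformation of level $a$ with no centre in $Z$.
\begin{itemize}
\item[(i)] $a=c$.
\item[(ii)] $Z$ satisfies $(J_N)$ for some $N\ge1$, and $a\ge c/N$.
\item[(iii)] $(X,D)$ is toroidal at $x$.
\end{itemize}
In cases {\rm(ii)} and {\rm(iii)} the deformation can be chosen narrow.
\end{prop}
\begin{proof}
Replace $\gamma$ by $\gamma(s^e)$, so that $\gamma^*t$ is an $e$-th power. Put $\gamma_h=\gamma(s(1+h))$, and note that $\gamma_h^*t/\gamma^*t\in1+hk[[s,h]]$.

We treat (i) and (ii) together, taking $N=0$ in (i). Condition $(J_0)$ holds because $Z$ is nowhere dense. Consider the scheme of pairs $(j,\nu)$, where $j$ is an $N$-jet of $X$ and $\nu=1+\nu_1h+\dots+\nu_Nh^N$, such that
\[
t(j(h))\equiv t(j(0))\,\nu(h)\pmod{h^{N+1}}.
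\]
Its part above $U$ is the scheme of $N$-jets of $U$. Let $W$ be the closure of this part. It is integral of dimension $(N+1)d$. A pair above $Z$ has $j\in J_N(D)_Z$. So by $(J_N)$, the preimage of $Z$ has dimension less than $(N+1)(d-1)+N=\dim W-1$.

The truncation of $(\gamma_h,\gamma_h^*t/\gamma^*t)$ is a $k[[s]]$-point of $W$, since its generic point lies above $U$. Lemma \ref{test} extends it to a pair $(j,\nu)$ over a test surface $R$, and provides $\lambda=\tau^a\in R$. Put $\lambda'=1$ in case (i) and $\lambda'=\lambda$ in case (ii). In both cases
\begin{equation}\label{lambda}
\lambda^{N+1}\in\tau^c\lambda'R .
\end{equation}
Together, $j$ and $\gamma_h$ define a homomorphism $A\to R[[h]]/h^{N+1}\gp R[[h]]$.

If $X$ is smooth, lift it to a homomorphism $\tilde\jmath:A\to R[[h]]$, and put $\Gamma=\tilde\jmath(\lambda h)$. Then $\Gamma(t)\equiv\tau\nu(\lambda h)$ modulo $\lambda^{N+1}h$.

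In general, lift only the coordinates, to a vector $\tilde\jmath\in R[[h]]^M$. Since $\nu$ and $\gamma_h^*t/\gamma^*t$ have a common lift, we can take the first coordinate in $\tau(1+hR[[h]])$. By \eqref{lambda}, $g(\tilde\jmath(\lambda h))\equiv0$ modulo $\tau^{2c_0}\lambda'h\gp$. Lemma \ref{newton} gives $\Gamma:A\to R[[h]]$ congruent to $\tilde\jmath(\lambda h)$ modulo $\tau\lambda'h\gp$.

In either case $\Gamma$ satisfies (b). Moreover $\Gamma(t)\in\tau(1+\lambda'hR[[h]])$, and $\Gamma\equiv\Gamma_0$ modulo $(\lambda h,\tau\lambda'h)$. This proves (i) and (ii).

In case (iii), apply Lemma \ref{test} with $W=X$, and put $\lambda=\tau^a$. Identify $\widehat\co_{X,x}$ with the completion of a toric ring $k[Q]$ at a closed point. Then $t$ is a monomial times a unit. Since $Q^{\rm gp}$ is free, the homomorphism $\mu\mapsto\gamma_h^*\chi^\mu/\gamma^*\chi^\mu$ lifts to a homomorphism $\mu\mapsto\nu_\mu$ from $Q^{\rm gp}$ to $1+hR[[h]]$. The map $\chi^\mu\mapsto\chi^\mu\nu_\mu(\lambda h)$ extends to the completion, and its restriction to $A$ is a narrow deformation.
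\end{proof}

\subsection{Proof of Theorem \ref{thmB}}
\begin{proof}
Part (1) follows from Lemmas \ref{curvetoval} and \ref{valtocurve}. For reduced $D$ it gives $s_x(\F)\ge\rho_x(\F)$.

Let $\gamma$ be a branch centred at $x$. The centres of a deformation of $\gamma$ specialize to $x$, so they lie only on components of $D$ through $x$. We also have
\begin{equation}\label{trivial}
\Sw(\gamma)/m(\gamma)\le S_a(\gamma)+an .
\end{equation}

For (2), use Proposition \ref{existence}(i) with $Z=\Sing D$. Theorem \ref{hu} and Proposition \ref{max}(i) give $S_c(\gamma)\le\rho_x(\F)$, and we conclude by \eqref{trivial}.

For (3), put $Z=D\setminus D^\circ$. Above a smooth point of $D$, the $N$-jets form a space of dimension $N(d-1)$. So $Z$ satisfies $(J_N)$ because $\Sing D$ does. Propositions \ref{existence}(ii) and \ref{max}(ii) give the inequality for a dense set of $a\ge c/N$, hence for all such $a$ by continuity. If all $r_i(\xi)\ge a$, then $S_a(\xi)+an=\Sw_\xi(\F)$, which gives the last assertion.

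For (4), suppose first that $(X,D)$ is toroidal at $x$. Use Proposition \ref{existence}(iii) with the closed set $\Sing D$. As in (2), we get $S_a(\gamma)\le\rho_x(\F)$ for arbitrarily small $a$, so $s_x(\F)\le\rho_x(\F)$.

This argument works over any algebraically closed extension of $k$. By Lemma \ref{arcs}, in the general case we therefore have $\Sw(\beta)\le\rho_x(\F)m(\beta)$ for every arc $\beta$ centred at a point of $D\setminus Z$ which specializes to $x$. Propositions \ref{existence}(ii) and \ref{max}(i), with $N\to\infty$, again give $S_a(\gamma)\le\rho_x(\F)$ for arbitrarily small $a$. Here $Z$ is nowhere dense by $(J_1)$. We conclude by \eqref{trivial}.
\end{proof}

\section{Theorem A}
\begin{thm}[Theorem A]\label{thmA}
Conjecture A holds for every normal variety $X$, every effective Cartier divisor $\Delta$ supported on $D$, and every lisse sheaf $\F$ on $U$.
\end{thm}

\subsection{Proof of Theorem \ref{thmA}}
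\begin{proof}
(i)$\Rightarrow$(ii). Shrink $X'$ around $\xi'$ so that its boundary is a smooth irreducible divisor $E$. Since $f$ is the identity on $U$, a branch of $(X',E)$ is also a branch $\gamma$ of $(X,D)$. It satisfies $\ord\gamma^*\Delta=\ord_{\xi'}(f^*\Delta)\cdot\ord\gamma^*E$. So (i) and Theorem \ref{hu} give (ii).

(ii)$\Rightarrow$(i). Let $\gamma$ be a branch, and take $v$ from Lemma \ref{curvetoval}. It suffices to realize $v$ on a variety $X'$ as in (ii). Let $X_1$ be a normal variety, birational over $X$, on which $v$ is a prime divisor $E$. Shrink $X_1$ around the generic point of $E$ so that $X_1$ and $E$ are smooth, $E$ is the set-theoretic preimage of $D$, and $X_1\setminus E\to U$ is an open immersion. Glue $U$ and $X_1$ along $X_1\setminus E$. The result $X'$ is separated over $X$, because $X_1\setminus E=U\times_XX_1$. It is smooth, with boundary $E$. Hence
\[
\Sw(\gamma)\le\Sw_v(\F)\le v(\Delta)=\ord\gamma^*\Delta.\qedhere
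\]
\end{proof}

\section{Counterexamples and the classification on surfaces}
We call $D$ \emph{nodal} at one of its codimension one points if its local ring there is regular or is a node in the sense of \cite[1.41]{Kol}.

\begin{thm}\label{thmC}
\leavevmode
\begin{itemize}
\item[(1)] Let $X$ be affine, and let $D=\operatorname{div}(t)$ be reduced. Suppose $D$ is not nodal at a codimension one point $\zeta$. Then there is a lisse sheaf $\F$ on $U$ with $s_x(\F)>\rho_x(\F)$ at every closed point $x$ in the closure of $\zeta$.
\item[(2)] For every $p$, Conjecture B fails for a pair in which $X$ is a complete intersection of dimension $3$ with an isolated singularity, and $D$ is normal with an isolated singularity.
\end{itemize}
\end{thm}

\begin{coro}\label{surfaces}
Let $X$ be a normal surface, let $D$ be reduced, and let $x\in D$ be closed. The equality $s_x(\F)=\rho_x(\F)$ holds for all lisse sheaves $\F$, defined on the complement of $D$ in a neighbourhood of $x$, if and only if $D$ is smooth or has an ordinary node at $x$.
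\end{coro}
\begin{proof}
Necessity is Theorem \ref{thmC}(1). At a node, the flat morphism $t:X\to\mathbb A^1$ has the \'etale local form $y_1y_2=t^b$. So $(X,D)$ is toroidal at $x$, as it is at a smooth point of $D$. Apply Theorem \ref{thmB}(4) to a neighbourhood of $x$.
\end{proof}

\subsection{From one-forms to sheaves}
Let $X=\Spec A$ and $D=\operatorname{div}(t)$. Take monic polynomials $P_i\in A[1/t][y_i]$ of positive degree, and put
\[
B=A[1/t][y_1,\dots,y_l]/(P_1,\dots,P_l).
\]
Let $\omega\in B\otimes\Omega^1_U$ be nonzero at every generic point of $\Spec B$. For a divisorial valuation $v$, let $\mu_v(\omega)$ be the average order of $\omega$ at the geometric points of $\Spec B$ above the completion $K_v$, counted with multiplicity.

\begin{prop}\label{forms}
Let $\Sigma$ be a finite set of divisorial valuations with $v(t)>0$. For every large $M$ there is a nonzero lisse sheaf $\F$ on $U$ such that
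\[
\Sw_v(\F)=\rk\F\cdot\big(pM\,v(t)-\mu_v(\omega)\big)\qquad\text{for all }v\in\Sigma .
\]
Its slopes at these valuations tend to infinity with $M$.
\end{prop}
\begin{proof}
We use the familiar device of perturbing $p$-th powers to obtain \'etale coverings, as in \cite{Ked1}. Write $\omega=\sum_jb_j(y)\,da_j$, with $a_j\in A[1/t]$ and polynomials $b_j$ over $A[1/t]$. For $N\ge1$, the equations
\[
P_i(y_i)^p=t^Ny_i,\qquad z_j^p-t^Nz_j=b_j(y)
\]
define a finite \'etale covering $\pi:V'\to U$. Put $g=\sum_jz_j^pa_j$, so that $dg=\sum_jz_j^p\,da_j$. Let $v\in\Sigma$ and $N\to\infty$. By continuity of roots, the values of $(y_i,z_j^p)$ at the geometric points of $V'$ above $K_v$ tend to the values of $(y_i,b_j(y))$ at those of $\Spec B$. All multiplicities are multiplied by the same power of $p$. Fix $N$ so large that $dg$ has average order $\mu_v(\omega)$ for every $v\in\Sigma$.

Put $f=g/t^{pM}$ and $\F=\pi_*\mathcal L(f)$. Let $L$ be a completion of $V'$ above $v\in\Sigma$, and let $r_L$ be the largest slope of $L/K_v$. Put $r=pM\,v(t)-\ord(dg)$. We claim that for large $M$, the summand of $\F$ induced from $L$ has the single slope $r$. Summing over $L$ then proves the proposition.

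The linear part of $\theta(f)$ is $df=t^{-pM}dg$, which has order $-r$. For $|\alpha|\ge2$ and $M$ large, Proposition \ref{taylor} gives
\[
\ord f_\alpha+r|\alpha|\ge\ord g-pM\,v(t)+2(r-r_L)>0 .
\]
So on the closed polydisc $\{\ord h_i\ge r\}$, the series $\theta(f)-f$ is integral and reduces to a nonzero linear form. Let $w^p-w=f$. Then $\theta(w)-w$ is a root of $T^p-T=\theta(f)-f$, so it converges on $\{\ord h_i>r\}$. It does not converge on the closed polydisc, since $T^p-T$ is never a nonzero linear form when $T$ is a polynomial. By Proposition \ref{taylor}, the largest slope of $L(w)/K_v$ is $r$.

As $r>r_L$, the normal subgroup $G^r_{K_v,\log}$ lies in $G_L$. The Artin--Schreier character is nontrivial on it, and trivial on all deeper ramification groups. By normality, the same holds for the conjugates of the character. This proves the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}(1)}
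\begin{proof}
A numerically log canonical surface pair has nodal reduced boundary \cite[Theorem 2.31]{Kol}. So the pair is not numerically log canonical at $\zeta$. This means the following. There is a resolution $Y$ of the two-dimensional scheme $\Spec\co_{X,\zeta}$, with exceptional curves $E_j$, such that one of the rational numbers $a_j$ defined by
\[
\Big(K_Y+\tilde D+\sum_jE_j\Big)\cdot E_i=\sum_ja_j\,E_j\cdot E_i\qquad\text{for all }i
\]
is negative, say $a_1<0$. Here a tilde on a divisor denotes the strict transform, and $\co(K_Y)=\Omega^d_{Y/k}$. Let $v$ be the valuation of $E_1$.

Let $\mathrm{Fr}_q$ be the $q$-th power Frobenius, and put
\[
M_q=\Gamma\big(X\setminus\Sing D,\ \mathrm{Fr}_q^*\Omega^1(\log D)\big).
\]
This is a finite reflexive $A$-module of rank $d$. Hence $\bar M=(M_q/tM_q)_\zeta$ is torsion-free over $O=\co_{D,\zeta}$. Let $\tilde O$ be the normalization of $O$, and put $\delta=\len(\tilde O/O)$. General $k$-linear combinations $\eta_1,\dots,\eta_d$ of generators of $M_q$ form a basis of $\tilde O\bar M$ over $\tilde O$. So the $O$-submodule they span has colength at most $d\delta$ in $\bar M$. Consequently, the zero divisor $Z_q$ of $\eta_1\wedge\dots\wedge\eta_d$ meets $D$ properly at $\zeta$, with $(Z_q\cdot D)_\zeta\le d\delta$. By the projection formula, the numbers $\tilde Z_q\cdot E_i\ge0$ are bounded independently of $q$.

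Regard $\eta_1\wedge\dots\wedge\eta_d$ as a rational section of $\co(q(K_Y+\tilde D+\sum E_j))$. Its divisor has the form $\tilde Z_q+\sum_jo_jE_j$, and so
\[
\sum_j(o_j-qa_j)\,E_j\cdot E_i=-\tilde Z_q\cdot E_i=O(1).
\]
The intersection matrix is negative definite, so $o_1=qa_1+O(1)$. For large $q$ this is negative. Then some $\eta_i$ has a pole along $E_1$, as a section of $\mathrm{Fr}_q^*\Omega^1_Y(\log E_1)$.

Write $\eta_i|_U=\sum_jb_j\otimes dg_j$ with $b_j,g_j\in A[1/t]$. Take $P_j=y_j^q-b_j$ and $\omega=\sum_jy_j\,dg_j$. Then $\mu_v(\omega)<0$, while $\mu_\xi(\omega)\ge0$ at every generic point $\xi$ of $D$. Proposition \ref{forms} gives a sheaf with $\Sw_v(\F)/v(t)>\Sw_\xi(\F)$ for all $\xi$. Lemma \ref{valtocurve} finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}(2)}
\begin{proof}
We use the classical description of the plane as the symmetric square of the line. Choose distinct $a_1,\dots,a_4\in k$ and an integer $e\ge9$ prime to $p$. Define $X$ over $\Spec k[z_0,z_1,z_2]$ by
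\[
t^e=z_0,\qquad u_j^e=a_j^2z_0-a_jz_1+z_2\quad(1\le j\le4),
\]
and let $D=\operatorname{div}(t)$. Any three of these five linear forms are independent. So $X$ is a complete intersection cone in $\mathbb A^5$, and $D$ is a complete intersection cone in $\mathbb A^4$. Both are smooth outside the origin, hence normal and integral.

Put $P(y)=y^2-(z_1/z_0)y+z_2/z_0$ and $B=A[1/t][y]/(P)$. Let $y'$ be the other root of $P$. Put $w_j=u_j/t$ and $Q(y)=\prod_j(y-a_j)$. Then $w_j^e=(y-a_j)(y'-a_j)$. Partial fractions and the identity $\sum_j1/Q'(a_j)=0$ give
\[
\frac{(y'-y)\,dy}{Q(y)}=e\sum_j\frac{y'-a_j}{Q'(a_j)}\,\frac{dw_j}{w_j}.
\]
Therefore $\omega=w_1w_2w_3w_4\,(y'-y)\,dy/Q(y)$ lies in $B\otimes\Omega^1_U$. It is nonzero, since $k(X)(y)$ is separable over $k(y,y',t)$.

Let $v$ be the degree valuation at the vertex, so that $v(t)=1$. The form $\omega$ is defined over a finite extension of the field of functions of degree zero. Hence $\mu_v(\omega)=0$.

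At the generic point $\xi$ of $D$, each $w_j$ has order $-1$. The polynomial $P$ splits over $K_\xi$, with roots of orders $-e$ and $0$. Taking $y$ to be the first root gives $\ord\omega\ge-4-e-e+4e=2e-4$. Taking the second gives $\ord\omega\ge-4-e$. So $\mu_\xi(\omega)\ge(e-8)/2>0$.

Proposition \ref{forms} now gives a sheaf with $\Sw_v(\F)>\Sw_\xi(\F)$. By Lemma \ref{valtocurve}, Conjecture B fails for it at the vertex.
\end{proof}

\begin{remark}
In this example the slopes along $D$ can be made arbitrarily large, and $\dim J_1(D)_{\Sing D}=4=2(d-1)$. So the strict inequality in $(J_1)$ cannot be relaxed in Theorem \ref{thmB}(3).
\end{remark}

\end{document}
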